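# Diagonal Padé approximants can converge to the wrong function inside the disc of convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a function $f$, holomorphic on the closed unit disc, whose full sequence of diagonal Padé approximants converges to a different function on an open subdisc. The convergence holds in capacity, and pointwise outside a set of Hausdorff dimension zero. Thus no subsequence converges to $f$ in capacity, and at almost every point of the subdisc no subsequence converges to the value of $f$. This answers two questions of Lubinsky and disproves Baker's patchwork conjecture.

## 1. Introduction

The diagonal Padé approximant of a germ $f$ at $0$ is $[n/n]=P/Q$, where $\deg P,\deg Q\le n$, $Q\not\equiv0$ and $Qf-P=O(z^{2n+1})$.

### Known results

If $f$ is meromorphic in $\mathbb C$, then $[n/n]\to f$ in measure and in logarithmic capacity (Nuttall [9], Pommerenke [10]). Stahl [13] extended this to functions with branch points. For functions holomorphic only in the unit disc $\mathbb D$, the full sequence need not converge in capacity (Rakhmanov [12], Lubinsky [5]), so one looks for good subsequences.

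Baker, Gammel and Wills [2] conjectured that, for $f$ meromorphic in $\mathbb D$, some subsequence converges locally uniformly away from the poles. Lubinsky [7] disproved this, and Buslaev [4] gave a holomorphic counterexample. In both examples the obstruction is isolated spurious poles, which do not prevent convergence in capacity. A weak capacity-type property always holds for a subsequence near $0$ [6].

To my knowledge, the following weaker forms of the conjecture have remained open. See [8, 14] for surveys.

* **Lubinsky's questions** [7, §8]. Let $f$ be meromorphic in $\mathbb D$ and holomorphic at $0$. (I) Does some subsequence converge to $f$ in capacity? (II) Given a point, does some subsequence converge to $f$ at that point?
* **Baker's patchwork conjecture** [1]. Let $f$ be holomorphic on $\overline{\mathbb D}$ apart from finitely many poles. Then there are finitely many subsequences such that, at each point other than a pole, one of them converges to $f$.

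### New result

**Theorem.** *There exist a function $f$ holomorphic in a neighbourhood of $\overline{\mathbb D}$, an open disc $U$ with $\overline U\subset\mathbb D$, a holomorphic function $g$ on $U$ with $|g-f|\ge1$, and $\kappa>0$ with the following property. For every sufficiently large $n$,*
$$\big|[n/n](z)-g(z)\big|\le e^{-\kappa n}$$
*for all $z\in U$ outside two discs of radius $e^{-\kappa n}$.*

**Corollary.** *For this $f$, no subsequence converges to $f$ in capacity or in measure on $U$. At every $z\in U$ outside a set of Hausdorff dimension zero, no subsequence converges to $f(z)$. Hence (I) and (II) have negative answers, and the patchwork conjecture fails even if infinitely many subsequences are allowed.*

*Proof.* The exceptional sets have capacity and area tending to $0$. The points lying in infinitely many of them form a set of dimension zero, because $\sum_n e^{-\delta\kappa n}<\infty$ for every $\delta>0$. ∎

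The function $g$ is another branch of $f$. The disc $U$ lies close to the unit circle, so the theorem does not settle the versions of the conjecture for entire functions or for a small neighbourhood of $0$.

### Method

We use the key idea of Baratchart and Yattselev [3], which builds on work of Nuttall and Suetin [15]. The linearized error is lifted to a two-sheeted surface and compared with a model having rational data. All but a bounded number of zeros of the model are forced, and the ratio of its two branches governs convergence.

In [3] that ratio favours the correct branch. We make it favour the wrong one. To a function with a cut along a segment we add two tiny singular sets. For every large $n$, at least one of them holds a positive proportion of the Padé poles slightly above itself. These poles bend the arc of poles that imitates the cut, pulling it out of a disc that contains all the singularities. Below the bent arc, the approximants follow the second branch.

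## 2. Two lemmas

Let $\gamma$ denote analytic capacity. Classically, $\gamma\le\operatorname{cap}$, and a continuum of diameter $d$ has $\gamma\ge d/4$. Tolsa proved that $\gamma$ is semiadditive and that the Cauchy transform satisfies a weak-type inequality for $\gamma$ ([16] and [17, Proposition 4.16]). We need the following cases. There is an absolute constant $C_0$ such that
$$\gamma(E_1\cup E_2\cup E_3)\le C_0\sum_i\gamma(E_i),\qquad \gamma\{|\Lambda|\ge\lambda\}\le C_0J/\lambda$$
for compact sets $E_i$, for $\lambda>0$, and for $\Lambda(s)=\sum_{l=1}^J\pm1/(s-s_l)$. The use of Tolsa's theorem to find contours for the argument principle follows Totik [18].

**Lemma 1.** *There is an absolute constant $K\ge100$ with the following property. Let $\Lambda$ be as above with $J\le600\lambda$, and let $\Pi_1,\Pi_2$ be monic polynomials. Then the annulus $K<|s|<2K$ contains a Jordan curve surrounding $0$ on which $|\Lambda|<\lambda$ and $|\Pi_1|,|\Pi_2|>1/2$.*

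*Proof.* Each set $\{|\Pi_i|\le1/2\}$ has logarithmic capacity at most $1$. So the compact set on which one of the three inequalities fails has $\gamma\le C_0(600C_0+2)$. Take $K$ larger than four times this number. No component of that set meets both $|s|=K$ and $|s|=2K$. Hence a Jordan curve avoiding the set separates these circles. ∎

Write $\Sigma(A)$ for the sum of the zeros of a polynomial $A$.

**Lemma 2.** *Let $R\ge32$ and let $N>m\geq 1$ be integers. Let $A_1,A_2$ be monic polynomials of degrees $\alpha,\beta$, with $\alpha+\beta\le m+1$ and all zeros in $|s|\le R/2$. Let $h$ be holomorphic in $|s|<R$, with $h(0)=0$ and supremum norm $\|h\|\le N/2$. Suppose that $cA_1e^{h}-A_2e^{Ns}$ vanishes to order at least $m$ at $0$ for some $c\ne0$. Then*
$$\Sigma(A_2)-\Sigma(A_1)=\frac{2\alpha\beta}{N}+O(R+\|h\|),$$
*with an absolute implied constant.*

*Proof.* **The case $h=0$.** Here we only assume that the zeros lie in $|s|\le R$. We show that
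$$\Sigma(A_2)=\alpha\beta/N+O(R).\tag{1}$$
Replacing $s$ by $-s$ and exchanging the polynomials then gives the same formula for $-\Sigma(A_1)$.

Formula (1) is trivial for $\beta\le2$. Otherwise, let $e_i$ be the elementary symmetric functions of the zeros of $A_2$, and put
$$T(y)=\sum_{i=0}^\beta(-N)^{\beta-i}e_{\beta-i}\;y(y-1)\cdots(y-i+1).$$
This polynomial is monic, and $\Sigma(T)=\binom\beta2+N\Sigma(A_2)$. The coefficient of $s^j$ in $A_2e^{Ns}$ is $N^{j-\beta}T(j)/j!$, and it vanishes for $\alpha<j<m$. So $\alpha+1,\dots,\alpha+\beta-2$ are zeros of $T$. Their sum is $\alpha\beta+\binom\beta2+O(N)$. It remains to show that the other two zeros are $O(NR)$.

Suppose $T(y)=0$. The expression $T(y)$ is symmetric in the zeros of $A_2$ and affine in each of them. By the Grace–Walsh–Szegő coincidence theorem [11, §3.4], it still vanishes when all these zeros are replaced by a suitable single point $s_0$ with $|s_0|\le R$. With $\lambda=Ns_0$, this says $C_\beta(y)=0$, where $C_j$ are the Charlier polynomials:
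$$\sum_jC_j(y)\frac{v^j}{j!}=e^{-\lambda v}(1+v)^y,\qquad C_{j+1}=(y-j-\lambda)C_j-j\lambda C_{j-1}.$$
Thus $y$ is an eigenvalue of a tridiagonal matrix with diagonal entries $j+\lambda$ and off-diagonal entries $\sqrt{j\lambda}$, where $j<\beta$. Gershgorin's theorem gives $|y|\le4NR$, proving (1).

**The general case.** We remove $h$ by a change of variable. For $u$ in the closed unit ball of $H^\infty(|s|<R)$, put
$$L_u(s)=\sum_i\pm\log\Big(1+\frac{u(s)-u(s_i)}{s-s_i}\Big).$$
The sum runs over the zeros $s_i$ of $A_1$, with sign $+$, and of $A_2$, with sign $-$. By the maximum principle each difference quotient has norm at most $4\|u\|/R$. Hence $\|L_u-L_v\|\le8N\|u-v\|/R$.

The map $u\mapsto(L_u-L_u(0)-h)/N$ is therefore $\frac12$-Lipschitz, and it preserves the ball. Its fixed point satisfies $u(0)=0$ and $\|u\|\le2\|h\|/N$. In particular $\xi=s+u(s)$ is a local coordinate at $0$.

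Let $\tilde A_1,\tilde A_2$ be the monic polynomials with zeros $s_i+u(s_i)$. The fixed-point equation gives
$$\frac{\tilde A_2(\xi)}{A_2(s)}\big(cA_1e^{h-Ns}-A_2\big)=ce^{-L_u(0)}\tilde A_1(\xi)e^{-N\xi}-\tilde A_2(\xi).$$
The first factor on the left is holomorphic, so the first case applies to $\tilde A_1,\tilde A_2$. The zeros have moved by a total of at most $N\|u\|\le2\|h\|$. ∎

## 3. The function

We work in a variable $x$, with interpolation at $\infty$. Let $\varepsilon>0$ be small. For $x\notin[-2,2]$, define $t=t(x)$ by $x=t+1/t$ and $|t|<1$. Put $\sigma=1/t-t$.

There are two *centres* $x_\pm=\pm5/2$, with local coordinates
$$s_\pm=\frac{x-x_\pm}{i\varepsilon}.$$
To each centre attach a sequence: $S_0=0$ and, for $k\ge1$,
$$S_k=4^k\ \text{ at }x_+,\qquad S_k=2\cdot4^k\ \text{ at }x_-.$$

Fix a centre and put $m_k=S_k-S_{k-1}$. For $|\tau|\ge2$, the maps $w\mapsto1/(\tau^{m_k}-w)$ are uniform contractions of the closed unit disc. So the continued fractions
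$$w_k=\cfrac1{\tau^{m_k}-\cfrac1{\tau^{m_{k+1}}-\cdots}}$$
are holomorphic and bounded by $1$.

Let $p_k,q_k$ be the polynomials in $\tau$ that solve
$$y_k=\tau^{m_k}y_{k-1}-y_{k-2},\tag{2}$$
with $(p_{-1},p_0)=(-1,0)$ and $(q_{-1},q_0)=(0,1)$. Put $r_k=q_kw_1-p_k$. Induction gives $r_k=w_1\cdots w_{k+1}$ and $|q_{k-1}/q_k|\le1$. Consequently, uniformly in $k$,
$$q_k=\tau^{S_k}\big(1+O(1/\tau)\big),\qquad r_k=\tau^{-S_{k+1}}\big(1+O(1/\tau)\big).\tag{3}$$

From now on we substitute
$$\tau=\varepsilon^{-2/5}se^{-s}.$$
Then $|\tau|\ge2$ on the annulus $3\varepsilon^{2/5}\le|s|\le\rho$, where $\rho=\frac15\log(1/\varepsilon)$. Let $G_\pm(s)=\sum_{j\ge1}g_j^\pm s^{-j}$ be the negative-power part of the Laurent series of $w_1$ on this annulus. Then
$$|g_j^\pm|\le(3\varepsilon^{2/5})^j,\qquad G_\pm-w_1\text{ extends holomorphically to }|s|<\rho.\tag{4}$$

Define
$$G(x)=G_+(s_+)+G_-(s_-),\qquad F=t+G,\qquad F^*=1/t+G,$$
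and let $V=\{x:|x-2i\varepsilon^{6/5}|<\varepsilon^{6/5}\}$.

**Proposition 3.** *For sufficiently small $\varepsilon$ there is $\kappa>0$ such that the following holds for all large $n$. If $\deg P,\deg Q\le n$, $Q\not\equiv0$ and $QF-P=O(x^{-n-1})$ at $\infty$, then $|P/Q-F^*|\le e^{-\kappa n}$ on $V$ outside two discs of radius $e^{-\kappa n}$.*

*Deduction of the Theorem.* The function $F$ is holomorphic outside the rectangle $|\operatorname{Re}x|\le3$, $|\operatorname{Im}x|\le3\varepsilon^{7/5}$. Let $H=\varepsilon^{-2}$. On the rectangle, $|x+iH|\le H+3\varepsilon^{7/5}+5\varepsilon^2$. On $\overline V$, $|x+iH|\ge H+\varepsilon^{6/5}$. Hence
$$z=\frac{H+\frac12\varepsilon^{6/5}}{x+iH}$$
maps the rectangle into $|z|>1$, and maps $V$ contractively onto a disc $U$ with $\overline U\subset\mathbb D$.

Put $f(z)=F(x)$ and $g(z)=F^*(x)$. On $V$ we have $t=-i+O(\varepsilon^{6/5})$, so $|g-f|=|\sigma|\ge1$. Multiplying the numerator and denominator of $[n/n]$ by $z^{-n}$ gives polynomials in $x$ as in Proposition 3. ∎

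The rest of the paper proves Proposition 3.

## 4. Lifting the error

**Conventions.** Put
$$\nu=\frac{n}{\log_2(1/\varepsilon)},\qquad\eta=\frac{\nu}{\log(1/\varepsilon)},\qquad M=\lceil10\nu\rceil,\qquad K_1=1000K.$$
All constants, including those in $O(\cdot)$, are absolute. We take $\varepsilon$ below an absolute threshold, and then $n\ge n_0(\varepsilon)$. Thus $\eta$ and $n\varepsilon$ are at least $1$, but are as small a fraction of $\nu$ as we wish.

We write $X\lesssim Y$ for $X\le C^\nu Y$, and $X\approx Y$ if also $Y\lesssim X$. So $\varepsilon^u\lesssim\varepsilon^v$ means $u\ge v-O(\eta)$. Since $t(x_\pm)=\pm1/2$,
$$|t|^{n+1}\approx\varepsilon^\nu\qquad\text{for }|s_\pm|\le K_1.$$

The $t$-sphere is a two-sheeted cover of the $x$-sphere. Sheet 1 is $|t|<1$ and sheet 2 is $|t|>1$. A star denotes the substitution $t\mapsto1/t$. Functions of $t$, when viewed as functions of $x$ or $s$, are evaluated on sheet 1.

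Away from the preimages of the discs $|s_\pm|\le3\varepsilon^{2/5}$, define on both sheets
$$\Phi(t)=Q(x)\big(t+G(x)\big)-P(x),\qquad B(t)=t^{-n-1}\Phi(t).$$
Thus $\Phi=QF-P$ and $\Phi^*=QF^*-P$. The function $B$ is holomorphic at $0$ by the Padé condition, and at $\infty$ by the degree bounds. Moreover,
$$t^{n+1}\sigma Q=B^*-t^{2n+2}B.\tag{5}$$
In particular $B\not\equiv0$. Normalize $(P,Q)$ so that $\max_{|t|=1}|B|=1$. The left side of (5) is a polynomial in $t$, so
$$|t^{n+1}\sigma Q|\le2\qquad(|t|\le1).\tag{6}$$

**A rational model.** Let $G^M$ be obtained from $G$ by keeping the first $M$ terms of each of $G_\pm$. Write
$$B=t^{-n-1}\big(Q(t+G^M)-P\big)+t^{-n-1}Q(G-G^M).$$
Represent $B-B(\infty)$ by Cauchy's formula on the four curves lying over $|s_\pm|=1$. The first summand contributes its principal parts at $t=\pm\frac12,\pm2$. By (4) and (6), the second summand is $\lesssim\varepsilon^{-2\nu}\varepsilon^{4\nu}$ on these curves. Hence
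$$B=B_0+E,\qquad|E|\lesssim\varepsilon^{2\nu}\quad\text{on both sheets wherever }|s_+|,|s_-|\ge2,\tag{7}$$
where
$$B_0(t)=\frac{\Pi(t)}{\big((t^2-4)(t^2-\frac14)\big)^M},\qquad\deg\Pi\le4M.$$

By *the zeros* we mean the zeros $\zeta_1,\dots,\zeta_{4M}$ of $\Pi$, of which $4M-\deg\Pi$ are placed at $\infty$. Let
$$[t,\zeta]=\frac{|t-\zeta|}{\sqrt{(1+|t|^2)(1+|\zeta|^2)}}\le1$$
be the chordal distance. Then
$$|B_0(t)|\approx\prod_{l=1}^{4M}[t,\zeta_l]\Big/\prod_{\omega\in\{\pm\frac12,\pm2\}}[t,\omega]^M.\tag{8}$$
Indeed, the two sides are proportional. The proportionality constant is $\approx1$, because $\frac12\le\max_{|t|=1}|B_0|\le2$ and the mean of $\log[t,\zeta]$ over $|t|=1$ is bounded uniformly in $\zeta$.

The four poles form reciprocal pairs, so
$$\frac{B_0}{B_0^*}=\prod_{l=1}^{4M}\mathfrak b(t,\zeta_l),\qquad\mathfrak b(t,\zeta)=\frac{t-\zeta}{1-\zeta t}=\frac1{\mathfrak b(t,1/\zeta)}.\tag{9}$$

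## 5. All but two zeros lie near the centres

**Proposition 4.** *At least $2M-1$ zeros lie over each of the discs $|s_\pm|<2K$.*

Fix a centre $x_0$, with coordinate $s$. Put $t_0=t(x_0)$ and $D=\{|x-x_0|<1/4\}$. We prove the assertion at $x_0$ under the assumption
$$\text{at most }2M+1\text{ zeros lie over }D.\tag{10}$$
This suffices. Assumption (10) holds at one of the centres, and the conclusion there implies (10) at the other. All formulas in this section will then hold at both centres.

### Step 1. The sizes of the two branches

Let $s_l$ denote the $s$-coordinate of a zero over $D$. Let $\Pi_i(s)$ be the monic polynomial whose zeros are the $s_l$ on sheet $i$ with $|s_l|\le2K_1$. Define real numbers $a,b,\theta$ by
$$\varepsilon^{-a}=\varepsilon^{-M}\prod_l\max(\varepsilon,[t_0,\zeta_l]),\qquad\varepsilon^{b}=\varepsilon^{-M}\prod_l\max(\varepsilon,[1/t_0,\zeta_l]),$$
$$\theta=2\nu-a-b.$$
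Comparing the factors in (8) one at a time gives
$$|B_0|\approx\varepsilon^{-a}|\Pi_1|,\qquad|B_0^*|\approx\varepsilon^b|\Pi_2|\qquad(2\le|s|\le K_1).\tag{11}$$
Note that $|\Pi_i|\lesssim1$ on this annulus and that $\max_{|s|=2}|\Pi_i|\ge1$. By (10), $\varepsilon^{b-a}\gtrsim\varepsilon$, so
$$b\le a+O(\eta).\tag{12}$$

We claim that
$$a\ge-\nu,\qquad b\le\nu,\qquad\nu/4\le\theta\le3\nu,\qquad|t^{-n-1}Q|\lesssim\varepsilon^{-a-\theta}\ \text{ on }|s|\le K_1.\tag{13}$$

Put $\mu=\max(2\nu-b,a,0)$. By (5), (7), (11) and the maximum principle, $|t^{-n-1}Q|\lesssim\varepsilon^{-\mu}$ on $|s|\le K_1$.

Expand $B=\sum_{j\in\mathbb Z}d_js^{-j}$. By (7) and (8), $|B|\lesssim1$ on $\partial D$, so $|d_j|\lesssim(4\varepsilon)^{-j}$ for all $j$. In particular, the terms with $j\le0$ contribute $\lesssim1$ on $|s|=2$.

For $j\ge1$, $d_j$ is also a Laurent coefficient of $t^{-n-1}QG_\pm(s)$. Integrating over $|s|=6\varepsilon^{2/5}$, where $|G_\pm|\le1$, gives $|d_j|\lesssim\varepsilon^{-\mu}(6\varepsilon^{2/5})^j$. The geometric mean of the two bounds, with weights $\frac14$ and $\frac34$, yields
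$$|d_j|\lesssim\varepsilon^{-3\mu/4}(6\varepsilon^{1/20})^j\qquad(j\ge1).$$
Summing on $|s|=2$ and using (7) and (11), we get
$$a\le\tfrac34\mu+O(\eta).$$

If $\mu$ were $a$ or $0$, we would have $\mu=O(\eta)$. Then $b\le O(\eta)$ by (12), contradicting $2\nu-b\le\mu$. Hence $\mu=2\nu-b=a+\theta$. Now (12) gives $b\le\frac67\nu+O(\eta)$, and therefore
$$\theta\ge\tfrac14(2\nu-b)-O(\eta)\ge\tfrac27\nu-O(\eta).$$

Finally, (5), (6), (7) and (11) give $\varepsilon^b\lesssim1+\varepsilon^{b+\theta}$. Since $\theta\ge\nu/4$, this forces $b\ge-O(\eta)$. Then $a\ge-O(\eta)$ by (12). This proves (13).

### Step 2. Two holomorphic functions with high contact

Choose $k$ with $S_{k-1}\le\theta<S_k$. For large $n$ we have $k\ge3$. Put
$$S=S_{k-1},\qquad m=m_k=3S,\qquad N=5S.$$
Then $S\le\theta<4S$ and $\nu/16<S\le3\nu$.

By (4), the function $\Phi-Qw_1$ is holomorphic in $|s|<\rho$. So are the functions
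$$Y_j=q_j\Phi-r_jQ=q_j(\Phi-Qw_1)+p_jQ.$$
They satisfy the recurrence (2). Put $X=Y_k$ and $Y=-Y_{k-2}$. Then
$$X-Y=\tau^mY_{k-1}\quad\text{vanishes to order at least }m\text{ at }s=0.\tag{14}$$

On $2\le|s|\le K_1$, formulas (5) and (7) give
$$X=q_kt^{n+1}(B_0+E_1),\qquad Y=r_{k-2}\,\sigma^{-1}t^{-n-1}(B_0^*+E_2),\tag{15}$$
where
$$E_1=E-\frac{r_k}{q_k}t^{-n-1}Q,\qquad E_2=E^*-t^{2n+2}B\Big(1+\frac{\sigma q_{k-2}}{r_{k-2}}\Big).$$
By (3),
$$|r_k/q_k|\approx\varepsilon^{8S},\qquad|r_{k-2}/q_{k-2}|\approx\varepsilon^{S/2},\qquad|r_{k-2}/q_k|\approx\varepsilon^{2S}.\tag{16}$$
Hence, by (13),
$$|E_1|\lesssim\varepsilon^{-a}(\varepsilon^\nu+\varepsilon^{8S-\theta})\lesssim\varepsilon^{-a+\nu/32},\qquad|E_2|\lesssim\varepsilon^b(\varepsilon^\nu+\varepsilon^{\theta-S/2})\lesssim\varepsilon^{b+\nu/32}.$$

Call $s$ *good* if $3\le|s|\le K_1-1$ and $|\Pi_1(s)|,|\Pi_2(s)|\ge\frac12$. At a good point, (11) and Cauchy's estimates show that $E_1/B_0$, $E_2/B_0^*$ and their $s$-derivatives are $\lesssim\varepsilon^{\nu/32}$. They are therefore smaller than $\frac12$ in modulus. This has two consequences.

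First, consider a Jordan curve of good points that surrounds $0$ and encloses $Z_i$ zeros from sheet $i$. By (3) and (15), the winding numbers along it are
$$\operatorname{wind}X=4S-M+Z_1,\qquad\operatorname{wind}Y=-S-M+Z_2.\tag{17}$$

Second, at every good point,
$$\frac{X'}X-\frac{Y'}Y=-N+\frac Ns+\Lambda(s)+O(n\varepsilon),\qquad\Lambda(s)=\sum_{\zeta_l\text{ over }D}\frac{\pm1}{s-s_l},\tag{18}$$
with sign $+$ on sheet 1 and $-$ on sheet 2. To see this, differentiate (15) logarithmically. The factor $q_k/r_{k-2}$ contributes $N\tau'/\tau+O(1)$. The factor $\sigma t^{2n+2}$ contributes $O(n\varepsilon)$. A factor in (9) contributes $\pm1/(s-s_l)+O(\varepsilon)$ if $\zeta_l$ lies over $D$, and $O(\varepsilon)$ otherwise.

### Step 3. Counting with the Wronskian

Apply Lemma 1 with $\lambda=N/4$. This is allowed because $4M\le44\nu\le600\lambda$. We obtain a curve $\Gamma$ of good points in $K<|s|<2K$. By (18),
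$$|X'/X-Y'/Y+N|<N\quad\text{on }\Gamma.$$
So the holomorphic function $W=X'Y-XY'$ does not vanish on $\Gamma$ and has the same winding number as $XY$. By (17), that number is $m-2M+Z_1+Z_2$.

By (14), $W=(X-Y)'Y-(X-Y)Y'$ vanishes to order at least $m-1$ at $0$. Hence $Z_1+Z_2\ge2M-1$, which proves Proposition 4. ∎

## 6. The displacement of the zeros

At most two zeros are not accounted for by Proposition 4. So at each centre we can choose $R\in\{8K,64K,512K\}$ such that no zero lies over $R/4<|s|<2R$.

Call the zeros over $|s|\le R/4$ *attached* to this centre. Let $Z_i$ be their number on sheet $i$, so that $|Z_1+Z_2-2M|\le1$. Put
$$\mathcal D=\sum_{\text{attached, sheet 2}}s_l\;-\sum_{\text{attached, sheet 1}}s_l,$$
and write $\mathcal D_\pm$ for its values at the two centres.

**Proposition 5.** $\operatorname{Re}(\mathcal D_++\mathcal D_-)\ge\nu/200-O(n\varepsilon)$.

*Proof.* **A formula valid at each centre.** Every point of the annulus $R/2\le|s|\le R$ is good, so $X$ and $Y$ do not vanish there. Let $A_1,A_2$ be the monic polynomials formed from the zeros of $X,Y$ in $|s|<R/2$. By (17), their degrees are
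$$\alpha=4S-M+Z_1,\qquad\beta=-S-M+Z_2,\qquad\text{so}\quad|\alpha+\beta-m|\le1.\tag{19}$$
Write $X/Y=c(A_1/A_2)e^{h-Ns}$, with $h$ holomorphic on $|s|\le R$ and $h(0)=0$.

Let $\Lambda_0$ be the part of $\Lambda$ coming from the attached zeros. On the annulus $\Lambda-\Lambda_0=O(1)$, so (18) becomes
$$h'+\Big(\frac{A_1'}{A_1}-\frac{A_2'}{A_2}-\frac Ns-\Lambda_0\Big)=O(n\varepsilon).$$
The bracket is holomorphic in $|s|\ge R/2$ and vanishes at $\infty$. It is therefore the Cauchy integral over $|s|=R/2$ of the whole left side, and so it is $O(n\varepsilon)$ on $|s|=R$. It follows that $\|h\|=O(n\varepsilon)$. The coefficient of $s^{-2}$ in the bracket gives
$$\Sigma(A_1)-\Sigma(A_2)+\mathcal D=O(n\varepsilon).$$
By (14), Lemma 2 applies. Thus, at each centre,
$$\mathcal D=\frac{2\alpha\beta}N+O(n\varepsilon).\tag{20}$$
The main term is nonnegative. It remains to show that it is at least $\nu/200$ at one centre.

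**One centre contributes.** All but two zeros are attached to some centre. The definitions of $a$ and $b$ therefore give $a=M-Z_1+O(\eta)$ and $b=Z_2-M+O(\eta)$. By (19), both equal $S+\beta+O(\eta)$. Hence
$$\nu=S+\beta+\theta/2+O(\eta).\tag{21}$$
Since $0\le\beta\le3S+1$ and $S\le\theta<4S$, this implies
$$\tfrac32S-O(\eta)\le\nu\le6S+O(\eta).$$

Let $S^\circ$ be the power of two with $\frac73\le\nu/S^\circ<\frac{14}3$. It belongs to the sequence $(S_k)$ of one of the centres, and we now work at that centre. There $S/S^\circ$ is a power of $4$, and the last display places it strictly between $\frac14$ and $4$. So $S=S^\circ$, that is,
$$\tfrac73S\le\nu<\tfrac{14}3S.\tag{22}$$

On $|s|=R$ we have $|X/Y|\approx\varepsilon^{\theta-2S}$, by (11), (15) and (16). We rule out two cases.

* Suppose $|X|<|Y|$ on the whole circle. Then $\theta\ge2S-O(\eta)$. Rouché's theorem and (14) give $\beta\ge m=3S$. So (21) gives $\nu\ge5S-O(\eta)$, contradicting (22).
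* Suppose $|X|>|Y|$ on the whole circle. Then $\theta\le2S+O(\eta)$. In the same way $\alpha\ge m$, so $\beta\le1$. Now (21) gives $\nu\le2S+O(\eta)$, contradicting (22).

Hence $|X|=|Y|$ somewhere on the circle, and $\theta=2S+O(\eta)$. By (19) and (21),
$$\beta=\nu-2S+O(\eta),\qquad\alpha=5S-\nu+O(\eta).$$
By (22), both are at least $S/4$. So $2\alpha\beta/N\ge S/40\ge\nu/200$. ∎

## 7. Proof of Proposition 3

Put
$$\kappa=\frac{\varepsilon}{1600\log_2(1/\varepsilon)},\qquad\text{so that}\quad4\kappa n=\frac{\varepsilon\nu}{400}.$$
At most two zeros are unattached. Let $x\in V$ be at distance at least $e^{-\kappa n}$ from their projections to the $x$-sphere. Recall that $t=t(x)=-i+O(\varepsilon^{6/5})$.

For an unattached zero $\zeta$,
$$|\mathfrak b(t,\zeta)|=\frac{[t,\zeta]}{[1/t,\zeta]}\ge[t,\zeta]\ge C^{-1}e^{-\kappa n}.$$

Since $t'(x_\pm)=-1/3$, an attached zero on sheet 1 has the form $\zeta_l=\pm\frac12-\frac13i\varepsilon s_l+O(\varepsilon^2)$. Therefore
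$$\log|\mathfrak b(t,\zeta_l)|=\log\Big|\frac{\zeta_l+i}{\zeta_l-i}\Big|+O(\varepsilon^{6/5})=-\frac8{15}\,\varepsilon\operatorname{Re}s_l+O(\varepsilon^{6/5}).$$
By (9), the sign is reversed for an attached zero on sheet 2.

Also $(2n+2)\log|t|=O(n\varepsilon^{6/5})$. Summing these estimates and using Proposition 5, we obtain
$$\begin{aligned}\log\Big|\frac{t^{2n+2}B_0}{B_0^*}\Big|&\ge\frac8{15}\,\varepsilon\operatorname{Re}(\mathcal D_++\mathcal D_-)-2\kappa n-O(1+n\varepsilon^{6/5})\\&\ge\frac{\varepsilon\nu}{375}-2\kappa n-O(1+n\varepsilon^{6/5})\ \ge\ 2\kappa n.\end{aligned}$$
The last inequality holds for small $\varepsilon$ and large $n$, because $n\varepsilon^{6/5}=\varepsilon\nu\cdot\varepsilon^{1/5}\log_2(1/\varepsilon)$.

It remains to pass from $B_0$ to $B$. At our point, $|B_0|\gtrsim1$ by (8), and $|t|^{-2n-2}\lesssim1$. By (7), $|E|,|E^*|\lesssim\varepsilon^{2\nu}$. Hence $\Phi\ne0$ and
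$$\Big|\frac{\Phi^*}\Phi\Big|=\Big|\frac{B_0^*+E^*}{t^{2n+2}(B_0+E)}\Big|\le3e^{-2\kappa n}.$$
In particular $\sigma Q=\Phi^*-\Phi\ne0$, and
$$\Big|F^*-\frac PQ\Big|=\Big|\frac{\sigma\Phi^*}{\Phi^*-\Phi}\Big|\le Ce^{-2\kappa n}\le e^{-\kappa n}$$
for large $n$. This proves Proposition 3, and with it the Theorem. ∎
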